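# Nilpotent divisors on very general abelian varieties

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $A$ be a complex abelian variety of dimension $g$, and let $CH(A)$ be its Chow ring with rational coefficients. Every $D\in \mathrm{Pic}^0(A)$ satisfies $D^{g+1}=0$, for reasons of dimension; this is the Fourier counterpart of Bloch's nilpotence theorem for zero-cycles [Bl]. The vanishing may come much earlier. A torsion class is already zero, and a class pulled back from an elliptic quotient has square zero. We prove that on a very general abelian variety torsion is the only cause of early vanishing:

*If $A$ is very general of dimension $g\ge k+\frac12(\sqrt{8k+1}-1)$, every divisor $D$ with $D^k=0$ in $CH^k(A)$ is a torsion divisor.*

The hypothesis holds for all $k\le g-\sqrt{2g}$, so the range is asymptotically the best possible. It also holds for $g\ge 2k$, and in that range the statement was conjectured by Voisin ([V3], Remark 1.5).

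The subject goes back to [V1]. Voisin shows there that the set of $D\in\mathrm{Pic}^0(A)$ with $D^k=0$ has dimension at most $k-1$, and that it is countable when $A$ is very general and $g\ge 2k-1$. For $k=2$, Colombo, Naranjo and Pirola [CNP] bound the dimension of the families in which this set contains a curve. In [V3] Voisin proves the statement above for $k=2$. She also proves its analogue for $k=2$ and very general Jacobians of genus $4$, and expects the same in every genus $g\ge 4$ (*loc. cit.*, Remark 1.4). We obtain this too, as a case of a theorem on arbitrary Hodge generic families.

As in [V3], the tools are Mumford's method of differential forms and the Ax–Schanuel theorem of [BCFN]. In [V3] one first classifies the infinitesimal invariants of square zero, and the Ax–Schanuel theorem then rules them out. We avoid any classification by working on the space of abelian varieties *equipped with $k$ holomorphic one-forms*. There the Ax–Schanuel theorem says that the integrals of these forms up to a non-torsion point can be moved freely while their periods stay fixed, as soon as there are enough moduli. A similar principle governs the rank of the Betti map, see [ACZ] and [G].

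Section 1 translates the problem into one on zero-cycles by means of the Fourier transform. Section 2 gives the form of the Ax–Schanuel theorem that we need, and section 3 applies it to periods. The main theorem is in section 4. In section 5 we turn to rational equivalence of zero-cycles. We show for instance that on a very general $A$, at most $g-\sqrt{2g}+1$ points which are distinct modulo torsion are always linearly independent in $CH_0(A)$.

## 1. Divisors and zero-cycles

**(1.1)** We work over $\mathbf C$, and all Chow groups have rational coefficients. For an abelian variety $A$ we put $A_{\mathbf Q}=A\otimes\mathbf Q=A/A_{\rm tors}$. We say that $A$ is *Hodge generic* if its Mumford–Tate group is $GSp_{2g}$.

A *family* is a polarized abelian scheme $\mathcal A\to S$ of relative dimension $g$ over a smooth irreducible variety. Its *number of moduli* is the dimension of the image of $S$ in the moduli space. The family is *Hodge generic* if one of its fibres is; this is then true outside a countable union of proper closed subvarieties of $S$. Examples are the complete families, with any type of polarization, and the family of all Jacobians of genus $g$.

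**(1.2)** Let $A$ be polarized, and let $\wp\in CH^1(A\times A)$ be the class of the Poincaré bundle. Write $D_x$ for its restriction to $\{x\}\times A$. The map $x\mapsto D_x$ is an isomorphism of $A_{\mathbf Q}$ onto $\mathrm{Pic}^0(A)\otimes\mathbf Q$. It extends to linear maps
$$\rho_j:\mathrm{Sym}^jA_{\mathbf Q}\longrightarrow CH^j(A).$$

The Fourier transform, defined by the correspondence $e^{\wp}$, is a linear automorphism of $CH(A)$ which sends $[x]$ to $e^{D_x}$ [B1]. In particular the class $[x]\in CH_0(A)$ depends only on the image of $x$ in $A_{\mathbf Q}$. For a formal combination $z=\sum c_i[x_i]$ with $c_i\in\mathbf Q$ and $x_i\in A_{\mathbf Q}$, define the *moments*
$$M_j(z)=\sum c_i\,x_i^j\in \mathrm{Sym}^jA_{\mathbf Q}.$$
Applying the Fourier transform, we find:

*The class of $z$ in $CH_0(A)$ is zero if and only if $\rho_j(M_j(z))=0$ for $0\le j\le g$.*

We denote by $V_k(A)$ the set of $x\in A$ with $D_x^k=0$. Equivalently, the $k$-th Pontryagin power of $[x]-[0]$ vanishes. This set is a countable union of closed subvarieties, of dimension at most $k-1$ ([V1], Lemma 0.7 and Theorem 0.8).

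**(1.3)** Let $y_1,\dots,y_N$ be sections of a family $\mathcal A\to S$, and let $c_i\in\mathbf Q$. We use two standard facts ([V2], §3.1). The set of $s\in S$ such that $\sum c_i[y_i(s)]=0$ in $CH_0(A_s)$ is a countable union of closed subvarieties. If this set is all of $S$, then $\sum c_i[y_i(S)]=0$ in $CH^g(\mathcal A)$ after shrinking $S$.

The following lemma is Mumford's argument [M], over an analytic base.

**Lemma 1.4.–** *Assume that $\sum c_i[y_i(S)]=0$ in $CH^g(\mathcal A)$. Let $B\to S$ be a holomorphic map from a complex manifold, and let $\omega$ be a holomorphic $m$-form on the total space of $\mathcal A_B=\mathcal A\times_SB$. Then $\sum c_i\,y_i^*\omega=0$ on $B$.*

*Proof*: The class of our cycle in the Dolbeault group $H^g(\mathcal A,\Omega^g)$ is zero. The map $\mathcal A_B\to\mathcal A$ is transverse to the sections, so this class pulls back to the class of $\sum c_i[y_i(B)]$. The latter current is therefore equal to $\bar\partial\tau$, for some current $\tau$ of bidegree $(g,g-1)$.

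Let $\pi:\mathcal A_B\to B$ be the projection. Then $\sum c_i\,y_i^*\omega=\pm\,\bar\partial\,\pi_*(\omega\wedge\tau)$. The current $\pi_*(\omega\wedge\tau)$ has bidegree $(m,-1)$, so it is zero. ∎

## 2. Sections which are horizontal along a dense leaf

The next statement is a form of the Ax–Schanuel theorem for connections of Blázquez-Sanz, Casale, Freitag and Nagloo [BCFN]. Their argument is short in this case, and we include it.

**Proposition 2.1.–** *Let $Z$ be a smooth irreducible variety, $\mathcal E$ an algebraic vector bundle on $Z$ with an integrable algebraic connection $\nabla$, and $\sigma$ an algebraic section of $\mathcal E$. For $z\in Z$, let $\mathfrak g_z\subset\mathrm{End}(\mathcal E_z)$ be the Lie algebra of the Zariski closure of the monodromy group.*

*Assume that $\sigma$ is horizontal along a connected, locally closed complex submanifold $L\subset Z$ which is Zariski dense. Then at some point $z\in Z$ the image of $\nabla\sigma:T_zZ\to\mathcal E_z$ contains $[\mathfrak g_z,\mathfrak g_z]\,\sigma(z)$.*

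*Proof*: Let $e$ be the rank of $\mathcal E$, and let $P$ be the variety of frames $p:\mathbf C^e\xrightarrow{\sim}\mathcal E_z$. It carries the algebraic $\mathfrak{gl}_e$-valued one-form $\Omega=p^{-1}\nabla p$ and the algebraic function $\Phi=p^{-1}\sigma$. They satisfy
$$d\Omega=-\,\Omega\wedge\Omega\ ,\qquad \nabla\sigma=p\,(d\Phi+\Omega\,\Phi).$$

We may replace $L$ by a small ball, which is still Zariski dense. A horizontal frame along $L$ then defines a lift $\tilde L\subset P$ on which $\Omega$ vanishes and $\Phi$ is constant. The Zariski closure of $\tilde L$ is irreducible and dominates $Z$, and $\Phi$ is constant on it. Let $W$ be a nonempty smooth open subset of this closure on which $\Omega:T_wW\to\mathfrak{gl}_e$ has constant rank. Then $\tilde L\cap W$ is connected and Zariski dense in $W$. Put $\mathfrak k_w=\Omega(T_wW)$.

We claim that $\mathfrak k_w$ does not depend on $w$. Let $v$ be a local holomorphic vector field on $W$ with $\Omega(v)=0$. The Lie derivative $\iota_v\,d\Omega+d\,\iota_v\Omega$ is zero, so the flow of $v$ preserves $\Omega$, and hence $\mathfrak k_w$. Thus the morphism $w\mapsto\mathfrak k_w$, from $W$ to a Grassmannian, has zero derivative along $\mathrm{Ker}\,\Omega$. It is therefore constant on $\tilde L\cap W$, and so on $W$. Call its value $\mathfrak k$.

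For vectors $v,v'$ tangent to $W$ we have $[\Omega(v),\Omega(v')]=-d\Omega(v,v')\in\mathfrak k$. So $\mathfrak k$ is the Lie algebra of a connected Lie subgroup $K\subset GL_e(\mathbf C)$. In the tautological frame, the pull-back of $\nabla$ to $W$ is $d+\Omega$; its monodromy is therefore contained in $K$.

Let $w\in W$, with image $z\in Z$. Since $W\to Z$ is dominant, the image of $\pi_1(W,w)$ has finite index in $\pi_1(Z,z)$. Hence $w^{-1}\mathfrak g_z w$ is contained in the Lie algebra $\bar{\mathfrak k}$ of the Zariski closure of $K$. By a theorem of Chevalley we have $[\bar{\mathfrak k},\bar{\mathfrak k}]=[\mathfrak k,\mathfrak k]$ ([Bo], 7.9). It follows that $[\mathfrak g_z,\mathfrak g_z]\subset w\,\mathfrak k\,w^{-1}$.

Finally $d\Phi=0$ on $W$, so the image of $\nabla\sigma$ at $z$ contains $w\,\mathfrak k\,\Phi(w)=w\,\mathfrak k\,w^{-1}\sigma(z)$. ∎

## 3. The periods of $m$ holomorphic forms

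**(3.1)** In this section $\mathcal A\to T$ is a Hodge generic family with $n$ moduli, and $x_1,\dots,x_r$ $(r\ge1)$ are sections which are linearly independent over $\mathbf Z$. After shrinking $T$ we may assume that $0,x_1,\dots,x_r$ are pairwise disjoint. We call a point $t\in T$ *good* if $A_t$ is Hodge generic and the points $x_a(t)$ are linearly independent. The other points form a countable union of proper closed subvarieties.

The relative cohomology groups
$$E_t=H^1\bigl(A_t,\{0,x_1(t),\dots,x_r(t)\};\mathbf Q\bigr)$$
form a local system, with an exact sequence
$$0\to R\to E\to H\to0.$$
Here $H_t=H^1(A_t,\mathbf Q)$, and $R=\mathbf Q^r$ is constant. Relative de Rham cohomology makes $\mathcal E=E\otimes\mathcal O_T$ an algebraic vector bundle, with an algebraic Gauss–Manin connection $\nabla$. A holomorphic one-form on $A_t$ has a well-defined class in $\mathcal E_t$, and these classes form an algebraic subbundle of $\mathcal E$.

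The monodromy of $E$ lies in the group
$$G\cong\mathrm{Hom}(H_t,R)\rtimes Sp(H_t)$$
of automorphisms of $E_t$ which are trivial on $R$ and symplectic on $H_t$. Its Lie algebra $\mathfrak g$ satisfies $[\mathfrak g,\mathfrak g]=\mathfrak g$.

**Lemma 3.2.–** *Let $Z$ be a smooth irreducible variety, and let $Z\to T$ be a morphism whose image contains a good point. If $\mathcal A_Z$ is not isotrivial, the monodromy group of $E$ on $Z$ is Zariski dense in $G$.*

*Proof*: Let $G'$ be the Zariski closure of this group. The connected algebraic monodromy group of $H$ on $Z$ is normal in the derived generic Mumford–Tate group ([A], Theorem 1), which is $Sp(H_t)$. It is nontrivial, because the family is not isotrivial. So $G'$ maps onto $Sp(H_t)$.

The subspace $G'\cap\mathrm{Hom}(H_t,R)$ is stable under $Sp(H_t)$. It is therefore of the form $\mathrm{Hom}(H_t,R')$, for a rational subspace $R'\subset R$. Suppose that $R'\neq R$, and choose a nonzero integral linear form $\lambda=(\lambda_a)$ on $R$ which vanishes on $R'$. Then $G'$ acts on $E_t/\mathrm{Ker}\,\lambda$ through $Sp(H_t)$. By complete reducibility, the extension
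$$0\to\mathbf Q\to E/\mathrm{Ker}\,\lambda\to H\to0$$
splits on $Z$.

Dually, there is a monodromy invariant class of integral one-chains whose boundary is a nonzero multiple of $\sum\lambda_a([x_a]-[0])$. Integration over these chains gives a single-valued holomorphic logarithm for a nonzero multiple $y$ of $\sum\lambda_ax_a$. So $y$ is divisible by every positive integer in the group of sections of $\mathcal A_Z$. (The divided sections are algebraic, being sections of finite étale coverings of $Z$.)

This group of sections is finitely generated by the Lang–Néron theorem [LN], since $\mathcal A_Z$ has no constant part. Hence $y=0$. This is impossible, because the $x_a$ are independent at a good point. ∎

**(3.3)** Fix $m$ with $1\le m\le g$. Let $Y$ be the variety of tuples $(t,u_1,\dots,u_m)$, where $t\in T$ and the $u_j$ are linearly independent holomorphic one-forms on $A_t$. It is smooth and irreducible, of dimension $\dim T+mg$. The $u_j$ define an algebraic section $\sigma$ of the pull-back of $\mathcal E^{\oplus m}$ to $Y$.

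Locally on $T$, trivialize $H$ and choose paths from $0$ to the points $x_a(t)$. In the resulting flat frame, $\sigma$ becomes the *period map*
$$\phi=(\phi',\phi''):Y\longrightarrow I\times\mathbf C^{mr},\qquad \phi'=([u_1],\dots,[u_m]),\qquad \phi''=\Bigl(\int_0^{x_a}u_j\Bigr)_{a,j}.$$
Here $I$ is the manifold of linearly independent, pairwise orthogonal $m$-tuples in the symplectic space $H_{\mathbf C}$. Thus $d\phi=\nabla\sigma$, and
$$\dim(I\times\mathbf C^{mr})=2mg-\binom m2+mr.$$
By Witt's theorem, $I\times\mathbf C^{mr}$ is a single orbit of $G(\mathbf C)$. Its tangent space at $\sigma(y)$ is therefore $\mathfrak g\,\sigma(y)$.

Along a fibre of the moduli map the abelian variety is locally constant, so $x_1$ can be viewed there as a map into a fixed abelian variety. We fix an integer $d$, with $0\le d\le m$, such that this map has rank at least $d$ at a general point of $T$. The value $d=0$ is always allowed.

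**Proposition 3.4.–** *If $n+d\ge m(g+r)-\binom m2$, the map $\phi$ is a submersion at some point of $Y$.*

*Proof*: Let $y=(t,u)$ be a very general point of $Y$. Then $t$ is good, and both $\phi$ and the moduli map have locally constant rank near $y$. Let $L$ be the local fibre of $\phi$ through $y$. It is a connected submanifold along which $\sigma$ is horizontal.

Suppose first that the moduli map is not constant on $L$. Let $Z$ be the smooth locus of the Zariski closure of $L$ in $Y$. This closure contains $y$, so a very general point of $Z$ lies over a good point of $T$. By Lemma 3.2 the monodromy on $Z$ is dense in $G$. Apply Proposition 2.1 to $L\cap Z$. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, we get a point $z\in Z$ at which the image of $\nabla\sigma$ contains $\mathfrak g\,\sigma(z)$. So $\phi$ is a submersion at $z$.

Suppose now that the moduli map is constant on $L$. Then $L$ lies in the local fibre $Y'$ of the moduli map through $y$, which has codimension $n$ in $Y$. Hence
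$$\mathrm{rk}_y\,\phi=\dim Y-\dim L=n+\mathrm{rk}_y\,(\phi|_{Y'}).$$

Over $Y'$ the abelian variety is constant, equal to $A_t$. So $Y'$ is open in $T'\times H^0(A_t,\Omega^1)^m$, where $T'\subset T$ is the local fibre of the moduli map, and $\phi'$ is the second projection. The rank of $\phi|_{Y'}$ is thus $mg+d'$, where $d'$ is the rank of $\phi''$ on $T'\times\{u\}$.

The subspace $dx_1(T_tT')$ of $\mathrm{Lie}(A_t)$ has dimension at least $d$, and $u_1,\dots,u_m$ are $m\ge d$ general linear forms on $\mathrm{Lie}(A_t)$. Hence $d'\ge d$. We conclude that
$$\mathrm{rk}_y\,\phi\ \ge\ n+mg+d\ \ge\ 2mg-\binom m2+mr,$$
and $\phi$ is a submersion at $y$. ∎

**Corollary 3.5.–** *Under the same hypothesis there exist a complex manifold $B$, a holomorphic map $B\to T$, and holomorphic one-forms $\omega_1,\dots,\omega_m$ on $\mathcal A_B$, such that:*

(i) *the map $y\mapsto y^*\omega_j$ is additive on the group of sections of $\mathcal A_B$;*

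(ii) *the $mr$ one-forms $x_a^*\omega_j$ are linearly independent at every point of $B$.*

*Proof*: Take for $B$ a small ball in the fibre of $\phi'$ through a point where $\phi$ is a submersion. Then $\phi''|_B$ is a submersion.

Each $u_j$ defines a holomorphic function $h_j$ on the total space of the bundle $\mathrm{Lie}(\mathcal A_B)$, linear on the fibres. The periods of $u_j$ are constant on $B$, so translation by a section of the period lattice changes $h_j$ by a constant. Hence $dh_j$ descends to a one-form $\omega_j$ on $\mathcal A_B$. For any section $y$ we have $y^*\omega_j=d\int_0^yu_j$, which gives (i) and (ii). ∎

## 4. The powers of divisors

**Theorem 4.1.–** *Let $A$ be a very general fibre of a Hodge generic family $\mathcal A\to S$ with $n$ moduli. Let $1\le m\le g$, and put*
$$\nu_m=n-mg+\binom m2.$$

a) *If $\Gamma\subset A_{\mathbf Q}$ is a subspace of dimension $r$ with $mr\le\nu_m$, the map $\rho_m:\mathrm{Sym}^m\Gamma\to CH^m(A)$ is injective.*

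b) *Every irreducible subvariety of $V_m(A)$, other than a torsion point, has dimension less than $m-\nu_m$.*

*Proof*: Let $f\in\mathbf Q[\xi_1,\dots,\xi_r]$ be a nonzero homogeneous polynomial of degree $m$. We can find $c_i\in\mathbf Q$ and linear forms $\ell_i=\sum_a\ell_{ia}\xi_a$ with integer coefficients such that
$$\sum_i c_i\,\ell_i^{\,m}=f,\qquad\quad \sum_i c_i\,\ell_i^{\,j}=0\quad\text{for }0\le j\le g,\ j\ne m.$$
Indeed the vectors $(1,\ell,\dots,\ell^g)$, $\ell\in\mathbf Z^r$, span $\bigoplus_{j\le g}\mathrm{Sym}^j\mathbf Q^r$, because a polynomial which vanishes on $\mathbf Z^r$ is zero. By (1.2), for $x=(x_1,\dots,x_r)\in A_s^r$ we have
$$f(D_{x_1},\dots,D_{x_r})=0\iff\sum c_i\,[\ell_i(x)]=0\ \text{ in }CH_0(A_s).$$

By (1.3), this condition defines a countable union of irreducible closed subvarieties $T$ of the fibre power $\mathcal A^r$. Letting $m$, $r$ and $f$ vary, we still have only countably many varieties $T$. We take $A=A_s$, with $s$ chosen so that each fibre $T_s$ is empty if $T$ does not dominate $S$, and has dimension at most $\dim T-\dim S$ otherwise.

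Suppose that a) fails. Then there are independent points $x_1,\dots,x_r$ of $A$ and a polynomial $f\ne0$ with $f(D_{x_1},\dots,D_{x_r})=0$. The point $x$ lies on one of the varieties $T$, which dominates $S$. The tautological sections of $\mathcal A_T$ are independent, since they are independent at $x$. We put $d=0$.

Suppose that b) fails for a subvariety $X$, of dimension $d\ge m-\nu_m$. We have $d\le m-1$ by (1.2). Take $r=1$ and $f=\xi_1^m$. Then $X$ is contained in one of the varieties $T$, which dominates $S$ with general fibres of dimension at least $d$. The tautological section embeds these fibres. It is not torsion, because $X$ contains a non-torsion point.

In both cases $\mathcal A_T$ is Hodge generic with $n$ moduli, and $n+d\ge m(g+r)-\binom m2$. Replace $T$ by a smooth open subset, small enough for (3.1), over which the cycle $\sum c_i[\ell_i(x)]$ vanishes in the Chow group of the total space (1.3). Let $B$ and $\omega_1,\dots,\omega_m$ be given by Corollary 3.5, and put $\alpha_{aj}=x_a^*\omega_j$. Lemma 1.4, applied to $\omega_1\wedge\dots\wedge\omega_m$, gives
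$$0=\sum_i c_i\ \bigwedge_{j=1}^m\Bigl(\sum_a\ell_{ia}\,\alpha_{aj}\Bigr)=\sum_{a_1,\dots,a_m}f_{a_1\dots a_m}\ \alpha_{a_11}\wedge\dots\wedge\alpha_{a_mm},$$
where $f_{a_1\dots a_m}=\sum_ic_i\,\ell_{ia_1}\cdots\ell_{ia_m}$.

The $\alpha_{aj}$ are independent, hence so are the exterior products on the right. So all the $f_{a_1\dots a_m}$ vanish. But $f=\sum f_{a_1\dots a_m}\xi_{a_1}\cdots\xi_{a_m}$, a contradiction. ∎

For a complete family we have $n=\binom{g+1}2$, and therefore
$$\nu_m=\binom{g-m+1}2.$$
When $k\le g$, the inequality $k\le\binom{g-k+1}2$ is equivalent to $g\ge k+\frac12(\sqrt{8k+1}-1)$. So the next corollary contains the result announced in the introduction.

**Corollary 4.2.–** *Let $A$ be a very general abelian variety of dimension $g$, with any type of polarization, and let $1\le k\le g$.*

a) *If $k\le\binom{g-k+1}2$, in particular if $g\ge 2k$, every divisor $D$ with $D^k=0$ in $CH^k(A)$ is torsion.*

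b) *Otherwise, $\dim V_k(A)\le k-1-\binom{g-k+1}2$.*

*Proof*: We have $NS(A)\otimes\mathbf Q=\mathbf Q\theta$, where $\theta$ is the polarization, and $\theta^k\neq0$ in cohomology. So $D^k=0$ forces $D\in\mathrm{Pic}^0(A)\otimes\mathbf Q$. Now apply Theorem 4.1 with $m=k$ and $r=1$. ∎

**Corollary 4.3.–** *In case* a)*, let $\theta$ be a symmetric ample class and let $D\in\mathrm{Pic}^0(A)$ be non-torsion. The classes $\theta^jD^i$, for $i\le k$ and $i+j\le g$, are linearly independent in $CH(A)$.*

*Proof*: Let $CH^p_s(A)$ be the subspace of $CH^p(A)$ on which pull-back by multiplication by any integer $q$ acts as $q^{2p-s}$ [B2]. The class $\theta^jD^i$ lies in $CH^{i+j}_i(A)$, so it suffices to show that it is nonzero. We know that $D^i\ne0$. By the hard Lefschetz theorem of [B3], Proposition 5.5, the map $\times\,\theta^j:CH^p_s(A)\to CH^{p+j}_s(A)$ is injective for $2p+j\le g+s$. Take $p=s=i$. ∎

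For Jacobians we have $n=3g-3$, so $\nu_2=g-2$. This gives:

**Corollary 4.4.–** *On the Jacobian of a very general curve of genus $g\ge4$, every divisor $D$ with $D^2=0$ is torsion. More generally, $\rho_2$ is injective on $\mathrm{Sym}^2\Gamma$ whenever $2\dim\Gamma\le g-2$.* ∎

**(4.5)** For $m=2$, Theorem 4.1 b) says that a Hodge generic family in which $V_2$ contains a curve has at most $2g-1$ moduli. This is the bound proved in [CNP] under a weaker hypothesis, and it is attained by hyperelliptic Jacobians.

The bound $g\ge4$ in Corollary 4.2 a) for $k=2$ is also sharp. Let $C$ be a very general plane quartic and let $o$ be a flex. Projection from the residual point of the flex line gives a pencil of degree $3$ containing $3o$. This pencil has another non-reduced member $2p+q$, with $p\ne o$.

The point $x=p-o$ of the Jacobian then satisfies $2[x]+[-2x]=3[0]$, so $6D_x^2=0$ by (1.2). It is not torsion. Otherwise $C$ would be a covering of $\mathbf P^1$ totally ramified at $p$ and $o$, hence with at most $8$ branch points, and such curves have at most $5$ moduli.

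## 5. Application to rational equivalence of zero-cycles

**(5.1)** Let $z=\sum_{i=1}^Nc_i[x_i]$, where the $x_i\in A_{\mathbf Q}$ are distinct and the $c_i$ are nonzero. We want to apply Theorem 4.1 to the first nonzero moment of $z$. For this we must bound the number of variables on which that moment depends.

We use the linear version of Kneser's theorem ([MZ], Theorem 3.3). Let $\Sigma$ be a finite set, and let $U,U'$ be subspaces of the algebra $\mathbf Q^\Sigma$ which contain the constants. Write $UU'$ for the span of their products. *If the only functions $h$ with $h\,UU'\subset UU'$ are the constants, then*
$$\dim UU'\ge\dim U+\dim U'-1.$$

The following consequence is a variant of the splitting theorem of Lovitz and Petrov [LP].

**Lemma 5.2.–** *Let $m\ge2$, and assume that $z\neq0$ and $M_j(z)=0$ for $j<m$. Then $M_m(z)\in\mathrm{Sym}^m\Gamma$ for a subspace $\Gamma\subset A_{\mathbf Q}$ with $(m-1)\dim\Gamma\le N-2$.*

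*Proof*: We argue by induction on $N$. Let $\Sigma=\{x_1,\dots,x_N\}$, and let $U\subset\mathbf Q^\Sigma$ be the space of restrictions of affine functions. The hypothesis says that the linear form $h\mapsto\sum c_ih(x_i)$ vanishes on $U^{m-1}$. The functions which preserve $U^{m-1}$ under multiplication form a subalgebra of $\mathbf Q^\Sigma$, so they are spanned by characteristic functions.

Suppose that this subalgebra contains the characteristic function of a nonempty proper subset of $\Sigma$. Then $z=z'+z''$, where $z'$ and $z''$ are nonzero, have disjoint supports, and both satisfy the hypothesis. The sum of the two subspaces given by induction has the required property.

Otherwise only the constants preserve $U^{m-1}$, and the same is then true of $U^j$ for $j\le m-1$. Let $\Gamma$ be the span of the $x_i-x_1$, so that $\dim U=\dim\Gamma+1$. Repeated use of Kneser's theorem gives
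$$(m-1)\dim\Gamma+1\le\dim U^{m-1}\le N-1.$$
Since the lower moments vanish, $M_m(z)=\sum c_i(x_i-x_1)^m$, which lies in $\mathrm{Sym}^m\Gamma$. ∎

**Theorem 5.3.–** *Let $A$ be a very general abelian variety of dimension $g$, and let $1\le k\le g$.*

a) *If $k\le\binom{g-k+1}2$, any $k+1$ points of $A$ which are pairwise distinct modulo torsion are linearly independent in $CH_0(A)$.*

b) *If $2k\le\binom{g-k+1}2$, for instance if $g\ge k+2\sqrt k$, then $\sum_{i=1}^k[x_i]=\sum_{i=1}^k[y_i]$ in $CH_0(A)$ if and only if, after renumbering, all the differences $x_i-y_i$ are torsion.*

*Proof*: The "if" part of b) follows from (1.2). If one of the other assertions fails, we get a nonzero formal combination $z$ of $N$ points of $A_{\mathbf Q}$ whose class in $CH_0(A)$ is zero. Put $\varepsilon=1$ in case a) and $\varepsilon=2$ in case b), so that $N-2\le\varepsilon(k-1)$.

Choose a linear form on $A_{\mathbf Q}$ which separates the points involved, and apply it to the moments of $z$. The Vandermonde determinant in case a), and Newton's identities in case b), show that $M_j(z)\ne0$ for some $j\le k$. Let $m$ be the smallest such $j$. By (1.2) we have $\rho_m(M_m(z))=0$. Since $\rho_0$ and $\rho_1$ are injective, $m\ge2$.

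Put $t=k-m$, and let $\Gamma$ be as in Lemma 5.2. Then
$$m\dim\Gamma\le\varepsilon\,\frac m{m-1}\,(m-1+t)\le\varepsilon(m+2t)=\varepsilon(k+t).$$
On the other hand the hypothesis implies $g-k+1\ge2$, so
$$\binom{g-m+1}2\ge\binom{g-k+1}2+t\,(g-k+1)\ge\varepsilon k+2t\ge\varepsilon(k+t).$$
By Theorem 4.1 a), $\rho_m$ is injective on $\mathrm{Sym}^m\Gamma$. This contradicts $M_m(z)\neq0$. ∎

The $g+2$ points $0,x,\dots,(g+1)x$ are always dependent in $CH_0(A)$ [Bl], so a) is again asymptotically optimal.

For the rational equivalence class of $k[0]$ a much smaller dimension suffices. Voisin proved that the effective cycles in this class form a countable set when $g\ge2k-1$. She suggested that a bound of the order of $\sqrt k$ should be enough ([V1], Remark 0.6).

**Proposition 5.4.–** *Let $A$ be very general of dimension $g\ge2$, and let $k\ge1$ satisfy $2(k-1)\le\binom{g-1}2$; this holds if $g\ge2\sqrt k+2$. If $\sum_{i=1}^k[x_i]=k[0]$ in $CH_0(A)$, all the $x_i$ are torsion points.*

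*Proof*: By (1.2) we have $\sum x_i=0$ in $A_{\mathbf Q}$, and $\rho_2(\sum x_i^2)=0$. So the $x_i$ span a subspace $\Gamma$ of dimension at most $k-1$. Theorem 4.1 a) gives $\sum x_i^2=0$ in $\mathrm{Sym}^2\Gamma$. Evaluating on a linear form $\lambda:\Gamma\to\mathbf Q$, we get $\sum\lambda(x_i)^2=0$. Hence every $x_i$ is zero in $A_{\mathbf Q}$. ∎

**(5.5)** We have not determined the exact threshold in Corollary 4.2 a) for $k\ge3$. When $\binom{g-k+1}2<k\le g$ and $T$ is generically finite over the moduli space, the general fibres of $\phi'$ for $m=k$ have dimension $\binom{g-k+1}2$. They carry no nonzero $k$-form, so our method gives nothing. The example in (4.5) shows that the conclusion can fail in this range. We do not know whether it does so for some $k<g$ when $g\ge4$.

## References

[A] Y. André: *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*. Compositio Math. **82** (1992), 1–24.

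[ACZ] Y. André, P. Corvaja, U. Zannier: *The Betti map associated to a section of an abelian scheme*. Invent. Math. **222** (2020), 161–202.

[B1] A. Beauville: *Quelques remarques sur la transformation de Fourier dans l'anneau de Chow d'une variété abélienne*. Algebraic geometry (Tokyo/Kyoto, 1982), LNM **1016**, 238–260. Springer, 1983.

[B2] A. Beauville: *Sur l'anneau de Chow d'une variété abélienne*. Math. Ann. **273** (1986), 647–651.

[B3] A. Beauville: *The action of $SL_2$ on abelian varieties*. J. Ramanujan Math. Soc. **25** (2010), 253–263.

[BCFN] D. Blázquez-Sanz, G. Casale, J. Freitag, J. Nagloo: *A differential approach to Ax–Schanuel, I*. arXiv:2102.03384.

[Bl] S. Bloch: *Some elementary theorems about algebraic cycles on Abelian varieties*. Invent. Math. **37** (1976), 215–228.

[Bo] A. Borel: *Linear algebraic groups*, 2nd edition. GTM **126**, Springer, 1991.

[CNP] E. Colombo, J. C. Naranjo, G. P. Pirola: *On the dimension of Voisin sets in the moduli space of abelian varieties*. arXiv:2004.06907.

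[G] Z. Gao: *Generic rank of Betti map and unlikely intersections*. Compositio Math. **156** (2020), 2469–2509.

[LN] S. Lang, A. Néron: *Rational points of abelian varieties over function fields*. Amer. J. Math. **81** (1959), 95–118.

[LP] B. Lovitz, F. Petrov: *A generalization of Kruskal's theorem on tensor decomposition*. arXiv:2103.15633.

[M] D. Mumford: *Rational equivalence of 0-cycles on surfaces*. J. Math. Kyoto Univ. **9** (1968), 195–204.

[MZ] D. Mirandola, G. Zémor: *Critical pairs for the product Singleton bound*. IEEE Trans. Inform. Theory **61** (2015), 4928–4937.

[V1] C. Voisin: *Chow rings and gonality of general abelian varieties*. Ann. H. Lebesgue **1** (2018), 313–332. We follow the numbering of arXiv:1802.07153.

[V2] C. Voisin: *Chow rings, decomposition of the diagonal, and the topology of families*. Annals of Math. Studies **187**, Princeton University Press, 2014.

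[V3] C. Voisin: *On the Chow ring of very general abelian varieties and a question of Pirola*. arXiv:2607.07053 (2026).
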